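\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathsf T}
\newcommand{\bord}{\partial}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
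\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{\mathsf{SL}}
\DeclareMathOperator{\SO}{\mathsf{SO}}
\DeclareMathOperator{\Hff}{dim_{H}}
\DeclareMathOperator{\Mink}{\overline{dim}_{M}}

\title{Anosov representations with large limit set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of Ahlfors' measure theorem for the domains of discontinuity of Anosov subgroups. In any flag manifold, a slim thickening of the limit set either has positive Hausdorff codimension or is the whole manifold, and the second case occurs exactly when the boundary of the group is a sphere of complementary dimension. We also show that the limit set itself has Minkowski codimension at least $1/2$, except possibly in projective spaces and in boundaries of rank one. This proves a conjecture of Ledrappier and Lessa. Both results come from a family of linear forms, the transverse Jacobians, whose critical exponents are at most $1$, with equality only for spheres.
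\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\G\subset\SO(1,n)$ be a convex cocompact subgroup. By a theorem of Ahlfors \cite{Ahl}, its limit set is either the whole sphere or a set of Lebesgue measure zero. Sullivan \cite{Sul} and Tukia \cite{Tuk} showed that in the second case its Hausdorff dimension is smaller than $n-1$. Thus the domain of discontinuity of $\G$, when not empty, misses only a set of positive codimension.

In a semi-simple Lie group $G$ of higher rank, the role of convex cocompact groups is played by Anosov subgroups (Labourie \cite{Lab}, Guichard--Wienhard \cite{GW}). Here the limit set and the complement of the domain of discontinuity are different objects. To obtain a proper action on a flag manifold one removes a Schubert variety for each limit point (\cite{GW}, Kapovich--Leeb--Porti \cite{KLPd}). The removed set is much larger than the limit set, and it can have small codimension even for a surface group. The classical argument uses conformality to move a definite portion of the domain to every scale. It does not apply, since the action is neither conformal nor expanding near the removed set.

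This paper bounds the size of both sets, for all Anosov subgroups of all semi-simple groups. Our starting point is an idea of Pozzetti--Sambarino--Wienhard \cite{PSW}. When the limit set is a Lipschitz manifold, they observe that its Lebesgue measure is distorted by a linear form on the Cartan subspace, the unstable Jacobian. Bounded overlap of shadows then controls the critical exponent of this form. A general limit set carries no Lebesgue measure. We use instead the Lebesgue measure of certain homogeneous spaces into which every limit set embeds.

\subsection*{Thickened limit sets}
Let $\Pi$ be the set of simple restricted roots of $G$ and $\iota$ the opposition involution. For $\theta\subset\Pi$ denote by $\F_\theta=G/P_\theta$ the associated flag manifold and by $o$ its base point. A $\theta$-Anosov subgroup $\G$ is word-hyperbolic, and has a limit set $\Lambda_\theta\subset\F_\theta$ homeomorphic to $\bord\G$ (see \S\ref{s.prelim}).

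Assume that $\theta=\iota\theta$, and let $\F$ be any flag manifold of $G$. A \emph{thickening} is a non-empty closed $P_\theta$-invariant subset $\T\subset\F$. It attaches to each flag $go\in\F_\theta$ the set $\Th(go)=g\T$. The thickening is \emph{slim} if transverse flags have disjoint thickenings. It is \emph{balanced} if, in addition, for each flag $f$ the thickenings of $f$ and of the flags transverse to $f$ cover $\F$. These notions correspond to the slim and balanced ideals of the Weyl group introduced in \cite{KLPd}. It is proved there that, for balanced $\T$, the group $\G$ acts properly and cocompactly on the complement of
$$\Th(\G)=\bigcup_{f\in\Lambda_\theta}\Th(f).$$
Our main result is the following.

\begin{thmA}\label{t.A}
Let $\G<G$ be $\theta$-Anosov and let $\T\subset\F$ be a slim thickening of codimension $m$.
\begin{enumerate}
\item If $\bord\G$ is not homeomorphic to $\bS^m$, then
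$$\Hff\Th(\G)<\dim\F.$$
\item If $\bord\G$ is homeomorphic to $\bS^m$, then $\Th(\G)=\F$, and the thickenings of the limit points are the fibers of a fiber bundle $\F\to\bord\G$. In this case $\T$ is balanced and is a single Schubert variety.
\end{enumerate}
\end{thmA}

\begin{cor}\label{c.ahlfors}
The domain of discontinuity associated to an Anosov subgroup and a balanced thickening is either empty, or dense and of full Lebesgue measure. It has full measure whenever the thickening is not a single Schubert variety.
\end{cor}

Case (ii) does occur. An example is a cocompact lattice of $\SL_2(\C)\subset\SL_4(\R)$, whose limit lines form the Hopf fibration of $\mathbb P(\R^4)$. We do not classify the flag manifolds in which it occurs. By Kassel--Tholozan \cite{KT}, such a classification would include the existence problem for compact quotients of pseudo-Riemannian hyperbolic spaces.

The closest earlier results concern the limit set itself, which is the case where $\T$ is a point. Lee--Oh \cite{LO} and Kim--Oh--Wang \cite{KOW} proved that it is either null or the whole flag manifold. Yao \cite{Yao} proved that a projective Anosov limit set in $\mathbb P(\R^d)$, $d\geq3$, has Hausdorff dimension smaller than $d-1$. Corollary \ref{c.limit} below extends the latter to every flag manifold. For thickenings, Dumas--Sanders \cite{DS} estimated the dimension for certain representations of surface groups into complex groups. We are not aware of a previous general result on the measure of $\Th(\G)$. The relation between empty domains and fibrations in (ii) appears in \cite{KLPd} and in Canary--Tsouvalas \cite{CT}, and our proof of (ii) follows that circle of ideas.

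\subsection*{A universal dimension gap}
In rank one, the dimension of a convex cocompact limit set can be full. Ledrappier--Lessa \cite{LL} discovered that higher rank is different. If $\G<\SL_d(\R)$ is Zariski dense and $\theta$-Anosov, they prove that the upper Minkowski dimension of $\Lambda_\theta$ is at most $\dim\F_\theta-(\#\theta-1)/2$. They conjecture \cite[\S1.1]{LL} that there is a gap for Zariski dense subgroups of every reductive group, as soon as $\theta$ contains two roots.

We prove this with a constant that does not depend on $G$. Zariski density is not needed, and a single root is almost always enough. Call $\theta$ \emph{exceptional} if it consists of one root, and this root is an end of the Dynkin diagram of a factor of type $A_n$, $n\geq 2$, or the simple root of a factor of rank one. In those cases $\F_\theta$ is a projective space or the boundary of a rank one symmetric space.

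\begin{thmA}\label{t.B}
Let $\theta\subset\Pi$ be non-empty and not exceptional. Then every $\theta$-Anosov subgroup of $G$ satisfies
$$\Mink\Lambda_\theta\leq\dim\F_\theta-\tfrac12.$$
One can replace $\frac12$ by $1$, unless $\theta$ is the set of simple roots that are not orthogonal to the highest root of some simple factor.
\end{thmA}

The reductive case follows by dividing by the center. The constant $1$ is optimal: for $p\geq3$, a cocompact lattice of $\SO(p,1)\subset\SO(p,2)$ has a limit set of codimension $1$ in the space of isotropic lines. We do not claim that $\frac12$ is optimal. For $\SL_d(\R)$ and many roots, the constant of \cite{LL} is larger than ours. The general statement is Proposition \ref{p.gap}, which gives better constants in specific cases (Example \ref{e.SL}).

\subsection*{The transverse Jacobian}
Both theorems follow from one statement on critical exponents. Assume that $\theta=\iota\theta$. Let $P_\theta^-=LN^-$ be the parabolic subgroup opposite to $P_\theta$, and $B^-\subset P^-_\theta$ the standard negative minimal parabolic subgroup. Let $\Sigma_\theta$ be the set of roots $\beta$ such that $\fg_{-\beta}\subset\fn^-$.

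\begin{defi}\label{d.sing}
A closed connected subgroup $N_0<N^-$ is \emph{singular} if it is normalized by $B^-\cap L$ and no flag of $N_0\cdot o$ is transverse to $o$. Its \emph{transverse Jacobian} is the linear form
$$\J=\sum_{\beta\in\Sigma_\theta}\dim\big(\fg_{-\beta}/(\fg_{-\beta}\cap\fn_0)\big)\,\beta.$$
\end{defi}

Denote by $a$ the Cartan projection, and by $h_\G(\J)$ the critical exponent of the series $s\mapsto\sum_{\g\in\G}e^{-s\J(a(\g))}$.

\begin{thmA}\label{t.C}
Let $\G<G$ be $\theta$-Anosov, and let $N_0<N^-$ be a singular subgroup of codimension $m$ with transverse Jacobian $\J$. Then
$$h_\G(\J)\leq1,$$
with equality if and only if $\bord\G$ is homeomorphic to $\bS^m$. Moreover the sums $\sum_{|\g|=n}e^{-\J(a(\g))}$ are bounded independently of $n$.
\end{thmA}

\begin{ex}
Let $G=\SO_0(p,q)$ with $p>q\geq2$, and let $\F_\theta$ be the space of isotropic lines. There is a singular subgroup $N_0$ such that $N_0\cdot o$ is open in the projectivization of a maximal isotropic subspace. Then $m=p-1$ and
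$$\J=(p-1)a_1-a_2-\cdots-a_q,$$
which is the unstable Jacobian $\J^u_{p-1}$ of \cite{PSW}. Theorem \ref{t.C} recovers the equality $h_\G(\J^u_{p-1})=1$ of \cite[\S8]{PSW} with no irreducibility assumption, and provides its converse.
\end{ex}

The limit set minus a point embeds in the slice $E=N^-/N_0$. The group $B^-$ acts on $E$, and each of its elements multiplies Lebesgue measure by a constant. This replaces conformality: shapes are distorted, but ratios of volumes are preserved. If $\bord\G$ is not a sphere of dimension $m$, its image in $E$ has a hole of definite volume, and we show that the translates of the holes have bounded overlap. The use of holes goes back to the rank one arguments quoted above.

\subsection{Plan of the paper}
In \S\ref{s.prelim} we recall what we need on Anosov subgroups. Section \ref{s.slices} introduces the slices, and \S\ref{s.exponent} proves Theorem \ref{t.C}. Theorem \ref{t.A} is proved in \S\ref{s.thick} and Theorem \ref{t.B} in \S\ref{s.gap}.

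\section{Preliminaries}\label{s.prelim}

\subsection{Semi-simple groups}
Throughout, $G$ is a connected semi-simple linear Lie group and $K$ is a maximal compact subgroup. We fix a Cartan subspace $\fa$ with closed Weyl chamber $\fa^+$, and put $A=\exp\fa$. The Weyl group is $W$, its longest element is $w_0$, and $\iota=-w_0$. We use a $K$-invariant inner product on $\fg$ for which $A$ acts by symmetric operators, and $K$-invariant Riemannian metrics on flag manifolds.

For a non-empty $\theta\subset\Pi$, let $\Sigma_\theta$ be the set of positive roots outside the span of $\Pi-\theta$. Let $W_\theta$ be generated by the reflections in the roots of $\Pi-\theta$. The standard opposite parabolic subgroups are $P_\theta=L_\theta N_\theta$ and $P_\theta^-=L_\theta N^-_\theta$, where $\fn_\theta^-=\bigoplus_{\beta\in\Sigma_\theta}\fg_{-\beta}$. We put
$$2\rho_\theta=\sum_{\beta\in\Sigma_\theta}(\dim\fg_\beta)\,\beta,\qquad B=P_\Pi,\qquad B^-=P_\Pi^-.$$
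Recall that $G=KB^-$, and that the double cosets of $P_\theta$ in $G$ correspond to those of $W_\theta$ in $W$.

For $g\in G$ choose a Cartan decomposition $g=k_g\exp(a(g))\,l_g$, with $k_g,l_g\in K$ and $a(g)\in\fa^+$, and put $U_\theta(g)=k_go$. One has $\|a(gh)-a(g)\|\leq\|a(h)\|$.

When $\theta=\iota\theta$, the flag $o^-=w_0o$ has stabilizer $P^-_\theta$, and we may take $U_\theta(g^{-1})=l_g^{-1}o^-$. Two flags are \emph{transverse} if they form a pair in the $G$-orbit of $(o,o^-)$. They are \emph{$\eps$-transverse} if the pair is at distance at least $\eps$ from the closed set of non-transverse pairs. The map $n\mapsto no$ is a diffeomorphism from $N_\theta^-$ onto the set of flags transverse to $o^-$.

\subsection{Anosov subgroups}
Let $\G<G$ be an infinite finitely generated subgroup with word length $|\cdot|$. It is \emph{$\theta$-Anosov} if there are $\mu,c>0$ such that
\begin{equation}\label{e.anosov}
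\alpha\big(a(\g)\big)\geq\mu|\g|-c\qquad\text{for all }\g\in\G\text{ and }\alpha\in\theta.
\end{equation}
It is then also $(\theta\cup\iota\theta)$-Anosov. We use the following facts.

\begin{thm}[Kapovich--Leeb--Porti \cite{KLPm,KLPa}, Bochi--Potrie--Sambarino \cite{BPS}]\label{t.boundary}
Let $\theta=\iota\theta$ and let $\G$ be $\theta$-Anosov. Then $\G$ is word-hyperbolic, and there is a continuous equivariant map $\xi:\bord\G\to\F_\theta$ sending distinct points to transverse flags. Suppose that $\g_i\to x\in\bord\G$ and $\g_i^{-1}\to y\in\bord\G$. Then $U_\theta(\g_i)\to\xi(x)$, and $\g_if_i\to\xi(x)$ whenever the flags $f_i$ converge to a flag transverse to $\xi(y)$.
\end{thm}

The limit set is $\Lambda_\theta=\xi(\bord\G)$. For general $\theta$ it is the projection of $\Lambda_{\theta\cup\iota\theta}$ to $\F_\theta$.

For $x\in\bord\G$, let $R(x)\subset\G$ be the union of the geodesic rays from the identity to $x$. We recall three standard properties of hyperbolic groups.
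\begin{itemize}
\item Every element of $\G$ lies within a uniformly bounded distance of some $R(x)$.
\item If $\g_i\to x$ and $\g_i^{-1}\to y$, then $\g_iz_i\to x$ for every sequence $z_i$ in $\G\cup\bord\G$ whose limit is not $y$.
\item Let $\g_i\in R(x_i)$ with $|\g_i|\to\infty$ and $x_i\to x$. Then $\g_i\to x$, and the sequences $\g_i^{-1}$ and $\g_i^{-1}x_i$ do not have a common limit along any subsequence.
\end{itemize}
The last property and Theorem \ref{t.boundary} give, by compactness:

\begin{lemma}\label{l.rays}
As $|\g|\to\infty$ with $\g\in R(x)$, the distance from $U_\theta(\g)$ to $\xi(x)$ tends to $0$ uniformly in $x$. There is $\eps_0>0$ such that $\g^{-1}\xi(x)$ is $\eps_0$-transverse to $U_\theta(\g^{-1})$ whenever $\g\in R(x)$ and $|\g|$ is large enough.
\end{lemma}

\section{Singular subgroups and their slices}\label{s.slices}

Until the end of \S\ref{s.thick} we fix $\theta=\iota\theta$ and a $\theta$-Anosov subgroup $\G$. We drop $\theta$ from the symbols $P_\theta$, $L_\theta$, $N_\theta$, $N^-_\theta$, $U_\theta$ and $\Lambda_\theta$. In this section and the next, $N_0<N^-$ is a singular subgroup of codimension $m$, with transverse Jacobian $\J$. Note that $m\geq1$, since some flags of $N^-o$ are transverse to $o$.

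\subsection{The slice}
Put $B^-_L=B^-\cap L$, so that $B^-=B_L^-N^-$. The \emph{slice} $E=N^-/N_0$ is diffeomorphic to $\R^m$ and carries an $N^-$-invariant smooth measure, denoted by $\vol$. As $B^-_L$ normalizes $N_0$, it acts on $E$ by conjugation, and so $B^-$ acts on $E$. There is a character $\chi:B^-\to\R_{>0}$ such that
$$\vol(sC)=\chi(s)\vol(C)\qquad\text{for all }s\in B^-\text{ and all Borel sets }C\subset E.$$
It is trivial on $K\cap B^-$ and on $N^-_\Pi$, and $\chi(\exp a)=e^{-\J(a)}$ for $a\in\fa$. The map
$$\psi:N^-o\to E,\qquad\psi(no)=nN_0,$$
is smooth and $B^-$-equivariant.

For $e\in E$, let $Y_e$ be the closure of $\psi^{-1}(e)$ in $\F_\theta$. Then $Y_{se}=sY_e$ for $s\in B^-$. In particular $Y_e$ depends continuously on $e$ for the Hausdorff distance. Also $Y_e\cap N^-o=\psi^{-1}(e)$. Since $N_0$ is singular and non-transversality is a closed condition,
\begin{equation}\label{e.clique}
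\text{no two flags of $Y_e$ are transverse; in particular }o^-\notin Y_e.
\end{equation}

\begin{lemma}\label{l.sphere}
Let $k\in K$ satisfy $ko^-\in\Lambda$. The map
$$\psi_k:\Lambda-\{ko^-\}\to E,\qquad f\mapsto\psi(k^{-1}f),$$
is continuous, injective and proper. It is onto if and only if $\bord\G$ is homeomorphic to $\bS^m$. A point $e$ lies outside its image if and only if $kY_e\cap\Lambda=\emptyset$.
\end{lemma}

\begin{proof}
Distinct flags of $\Lambda$ are transverse. So $\psi_k$ is defined and continuous, and it is injective by \eqref{e.clique}. If $f_i\to ko^-$ and $\psi_k(f_i)\to e$, then $o^-\in Y_e$, which is impossible. Hence $\psi_k$ is proper.

If $\psi_k$ is onto, then $\Lambda$ is the one-point compactification of $E$. Conversely, if $\Lambda$ is an $m$-sphere, the image of $\psi_k$ is open by invariance of domain and closed by properness, so it is $E$. The last assertion holds because $ko^-\notin kY_e$, while all other flags of $\Lambda$ lie in $kN^-o$.
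\end{proof}

\subsection{Renormalization}
For $\g\in\G$ and $k\in K$, choose $\kappa=\kappa(\g,k)\in K$ and $s=s(\g,k)\in B^-$ such that
\begin{equation}\label{e.frame}
\g\,\kappa=k\,s.
\end{equation}
They are unique up to right multiplication by $K\cap B^-$. The number
$$j(\g,k)=\chi\big(s(\g,k)\big)$$
does not depend on the choice, and
\begin{equation}\label{e.cocycle}
\kappa(\g,k)\,o^-=\g^{-1}ko^-,\qquad j(\g\g',k)=j(\g,k)\,j\big(\g',\kappa(\g,k)\big).
\end{equation}
For $\eps>0$ put
$$\G(k,\eps)=\bigcup\big\{R(x):\xi(x)\text{ is $\eps$-transverse to }ko^-\big\}.$$

\begin{lemma}\label{l.zoom}
Let $\eps>0$.
\begin{enumerate}
\item If $\g_i\in\G(k_i,\eps)$ and $\g_i^{-1}\to y\in\bord\G$, then $\kappa(\g_i,k_i)o^-\to\xi(y)$.
\item There is $\eps'>0$ such that, if $\xi(x)$ is $\eps$-transverse to $ko^-$ and $\g\in R(x)$, then $\g^{-1}\xi(x)$ is $\eps'$-transverse to $\kappa(\g,k)o^-$.
\item For every compact $C\subset E$ there is a compact $C'\subset E$ that contains $s(\g,k)C$ for all $k\in K$ and $\g\in\G(k,\eps)$.
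\end{enumerate}
\end{lemma}

\begin{proof}
For $\g$ in a finite set, (ii) and (iii) hold by compactness. So consider sequences $\g_i\in R(x_i)$ with $|\g_i|\to\infty$ and $\xi(x_i)$ $\eps$-transverse to $k_io^-$. Write $\kappa_i,s_i$ for the elements in \eqref{e.frame}. After extraction, $x_i\to x$, $k_i\to k$, $\kappa_i\to\kappa$, $\g_i^{-1}\to y$ and $\g_i^{-1}x_i\to x'$. Then $\g_i\to x$, $x'\neq y$, and $\xi(x)$ is transverse to $ko^-$.

Theorem \ref{t.boundary}, applied to $\g_i^{-1}$, gives $\kappa_io^-=\g_i^{-1}k_io^-\to\xi(y)$. This is (i). Item (ii) follows, since $\xi(x')$ and $\xi(y)$ are transverse.

For (iii), let $e_i=n_iN_0\in C$, where we may assume that $n_i\to n$ in $N^-$. The flags $\kappa_in_io$ converge to $\kappa no$, which is transverse to $\kappa o^-=\xi(y)$. Hence $\g_i\kappa_in_io\to\xi(x)$, and
$$s_ie_i=\psi(k_i^{-1}\g_i\kappa_in_io)\longrightarrow\psi\big(k^{-1}\xi(x)\big).$$
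So the points $s_ie_i$ stay bounded.
\end{proof}

Let $C_\eps\subset E$ be the image under $\psi$ of the flags that are $\eps'$-transverse to $o^-$, with $\eps'$ as in (ii). It is compact. By (ii) and \eqref{e.frame},
\begin{equation}\label{e.cover}
\psi\big(k^{-1}\xi(x)\big)\in s(\g,k)\,C_\eps\quad\text{if $\xi(x)$ is $\eps$-transverse to $ko^-$ and $\g\in R(x)$.}
\end{equation}

\section{The critical exponent of the transverse Jacobian}\label{s.exponent}

\subsection{Overlaps}
For a compact set $C\subset E$, a number $\eta>0$ and $\kappa\in K$, define the \emph{hole}
$$H(\kappa)=\{e\in C: d(\kappa Y_e,\Lambda)\geq\eta\}.$$
The first item of the next lemma plays the role of the bounded overlap of shadows in \cite[\S3.1]{PSW}. The second item involves all word lengths at once.

\begin{lemma}\label{l.overlap}
Given $\eps$, $C$ and $\eta$, there is $M$ such that, for all $k\in K$ and $n\geq0$, each point of $E$ belongs to at most $M$ sets of each of the following families:
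\begin{enumerate}
\item the sets $s(\g,k)\,C$, for $\g\in\G(k,\eps)$ with $|\g|=n$;
\item the sets $s(\g,k)\,H\big(\kappa(\g,k)\big)$, for $\g\in\G(k,\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that one of the statements fails. Balls of $\G$ are finite. So there are $k_i\in K$ and $\g_i,\g_i'\in\G(k_i,\eps)$ whose sets intersect, and such that $\g_i$, $\g_i'$ and $\delta_i=\g_i^{-1}\g_i'$ all have length tending to infinity. Write $\g_i\kappa_i=k_is_i$ and $\g_i'\kappa_i'=k_is_i'$. The intersection gives $e_i,e_i'\in C$ with $s_ie_i=s_i'e_i'$, and therefore
\begin{equation}\label{e.same}
\delta_i\,\kappa_i'Y_{e_i'}=\kappa_iY_{e_i}.
\end{equation}
After extraction, $\kappa_i,\kappa_i',e_i,e_i'$ converge to $\kappa,\kappa',e,e'$, and
$$\delta_i\to x,\qquad\delta_i^{-1}\to x',\qquad\g_i^{-1}\to y,\qquad\g_i'^{-1}\to y'$$
in $\bord\G$. By Lemma \ref{l.zoom}(i), $\kappa o^-=\xi(y)$ and $\kappa'o^-=\xi(y')$.

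We claim that
\begin{equation}\label{e.claim}
x'=y'\quad\Longrightarrow\quad\xi(x)\in\kappa Y_e.
\end{equation}
Indeed, choose $f_i\in\kappa_i'\psi^{-1}(e_i')$ converging to a flag of $\kappa'\psi^{-1}(e')$. The limit is transverse to $\kappa'o^-=\xi(x')$, so $\delta_if_i\to\xi(x)$. By \eqref{e.same}, $\delta_if_i\in\kappa_iY_{e_i}$, and the claim follows. Symmetrically, $x=y$ implies $\xi(x')\in\kappa'Y_{e'}$.

In case (i) we have $|\g_i|=|\g_i'|$. The Gromov product of $\g_i^{-1}$ and $\delta_i$ at the identity is then $|\delta_i|/2$, so $x=y$. In the same way $x'=y'$. Now \eqref{e.claim} gives $\kappa o^-\in\kappa Y_e$, contradicting \eqref{e.clique}.

In case (ii), the sets $\kappa Y_e$ and $\kappa'Y_{e'}$ are at distance at least $\eta$ from $\Lambda$. So \eqref{e.claim} and its symmetric version give $x'\neq y'$ and $x\neq y$. But $x'\neq y'$ implies that $\g_i^{-1}=\delta_i\g_i'^{-1}$ tends to $x$, that is, $x=y$. This is a contradiction.
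\end{proof}

Put
$$S_n(k,\eps)=\sum_{\g\in\G(k,\eps),\ |\g|=n}j(\g,k).$$

\begin{prop}\label{p.sums}
\leavevmode
\begin{enumerate}
\item For each $\eps>0$, the sums $S_n(k,\eps)$ are bounded uniformly in $n$ and $k$.
\item If $\bord\G$ is not homeomorphic to $\bS^m$, then for each $\eps>0$ they decay exponentially in $n$, uniformly in $k$.
\item If $\bord\G$ is homeomorphic to $\bS^m$, there are $k$ and $\eps$ with $\inf_nS_n(k,\eps)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Take a compact set $C$ of positive volume. Lemmas \ref{l.zoom}(iii) and \ref{l.overlap}(i) give $S_n(k,\eps)\vol(C)\leq M\vol(C')$.

(ii) Consider the compact set $K_\Lambda=\{\kappa\in K:\kappa o^-\in\Lambda\}$. By Lemma \ref{l.sphere}, for each $\kappa\in K_\Lambda$ there is $e\in E$ with $d(\kappa Y_e,\Lambda)>0$. This distance is continuous in $(\kappa,e)$. By compactness we can choose $C$ and $\eta$ so that
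$$\vol H(\kappa)\geq\eta\quad\text{for all $\kappa$ in a neighborhood of }K_\Lambda.$$
By Lemma \ref{l.zoom}(i), $\kappa(\g,k)$ lies in this neighborhood whenever $\g\in\G(k,\eps)$ is long enough, uniformly in $k$. Lemmas \ref{l.zoom}(iii) and \ref{l.overlap}(ii) bound the sum of $j(\g,k)$ over these $\g$ by $M\vol(C')/\eta$. The finitely many short elements contribute a bounded amount. Thus, for every $\eps>0$,
\begin{equation}\label{e.total}
T(\eps):=\sup_{k\in K}\sum_{\g\in\G(k,\eps)}j(\g,k)<\infty.
\end{equation}

Now let $t_n=\sum_{l\geq n}S_l(k,\eps)$. An element of $\G(k,\eps)$ of length at least $n$ lies on a ray towards a point $x$ such that $\xi(x)$ is $\eps$-transverse to $ko^-$. Cutting this ray at time $n$, we write the element as $\g\g'$, where $\g\in\G(k,\eps)$ has length $n$ and $\g'\in R(\g^{-1}x)$. By Lemma \ref{l.zoom}(ii), $\g'\in\G(\kappa(\g,k),\eps')$. So \eqref{e.cocycle} and \eqref{e.total} give
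$$t_n\leq T(\eps')\,S_n(k,\eps)=T(\eps')\,(t_n-t_{n+1}).$$
We may enlarge $T(\eps')$ to be greater than $1$. Then $t_{n+1}\leq(1-1/T(\eps'))\,t_n$, and $t_0\leq T(\eps)$.

(iii) Take $k\in K_\Lambda$ and a compact set $C\subset E$ of positive volume. By Lemma \ref{l.sphere}, $C=\psi_k(D)$ for a compact set $D\subset\Lambda-\{ko^-\}$. The flags of $D$ are $\eps$-transverse to $ko^-$ for some $\eps>0$. By \eqref{e.cover}, $\vol(C)\leq S_n(k,\eps)\vol(C_\eps)$ for every $n$.
\end{proof}

\subsection{Comparison with the Cartan projection}

\begin{lemma}\label{l.cartan}
\leavevmode
\begin{enumerate}
\item For each $\eps>0$ there is $c_\eps$ such that $j(\g,k)\leq c_\eps\,e^{-\J(a(\g))}$ for all $k\in K$ and $\g\in\G(k,\eps)$.
\item There are $\eps,c>0$ and a compact set $\Omega\subset K$ of positive Haar measure with the following property. If $\g\in\bigcup_xR(x)$ is long enough and $k^{-1}k_\g\in\Omega$, then $\g\in\G(k,\eps)$ and $j(\g,k)\geq c\,e^{-\J(a(\g))}$.
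\end{enumerate}
\end{lemma}

\begin{proof}
Write $a=a(\g)$. We use two elementary facts. If $p$ stays in a compact subset of $B$ or of $N$, then $\exp(-a)\,p\exp(a)$ stays bounded for $a\in\fa^+$. If $g$ stays in a compact subset of $G$, then $g=s'\kappa^{-1}$ with $\kappa\in K$ and $s'$ in a compact subset of $B^-$.

(ii) The set $N^-_\Pi B$ is open in $G$ and contains the identity. Let $\Omega$ be a compact neighborhood of the identity in $K\cap N_\Pi^-B$. If $k^{-1}k_\g\in\Omega$, then $k^{-1}U(\g)$ lies in the compact subset $\Omega o$ of $N^-o$. By Lemma \ref{l.rays}, $\g\in\G(k,\eps)$ for a fixed $\eps$, once $\g$ is long enough. Write $k^{-1}k_\g=np$ with $n\in N^-_\Pi$ and $p\in B$ bounded. Then
$$k^{-1}\g=n\exp(a)\cdot\big(\exp(-a)\,p\exp(a)\,l_\g\big),$$
and the last factor is bounded. So $s(\g,k)=n\exp(a)s'$ with $s'$ bounded, and $j(\g,k)=e^{-\J(a)}\chi(s')$.

(i) We may assume that $\g$ is long. By Lemma \ref{l.rays}, $k^{-1}U(\g)$ then lies in a compact subset of $N^-o$. So $k^{-1}k_\g=nlu$ with $n\in N^-$, $l\in L$ and $u\in N$ bounded. Write $l\exp(a)=bk_L$ with $b\in B_L^-$ and $k_L\in K\cap L$. As above, $s(\g,k)=nbs'$ with $s'$ bounded. It therefore suffices to bound
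$$\chi(b)=\frac{\big|\det\Ad(b)|_{\fn^-}\big|}{\big|\det\Ad(b)|_{\fn_0}\big|}.$$
The numerator is the restriction of a character of $L$, and is comparable to $e^{-2\rho_\theta(a)}$.

Let $v$ be a unit vector spanning the top exterior power of $\fn_0$, inside the corresponding exterior power of $\fn^-$. It has weight $\J-2\rho_\theta$. The denominator is $\|bv\|$, which is comparable to $\|\exp(a)k_L^{-1}v\|$. The line $\R v$ is preserved by $B^-_L$, and $(N_\Pi\cap L)B_L^-$ is dense in $L$. So every weight of the $L$-module generated by $v$ is the weight of $v$ plus a sum of positive roots. Since $a\in\fa^+$, we obtain $\|\exp(a)k_L^{-1}v\|\geq e^{(\J-2\rho_\theta)(a)}$. This proves (i).
\end{proof}

\subsection{Proof of Theorem \ref{t.C}}
Put $Z_n=\sum_{|\g|=n}e^{-\J(a(\g))}$, and let $Z_n'$ be the same sum restricted to $\bigcup_xR(x)$. With $\eps$, $c$ and $\Omega$ as in Lemma \ref{l.cartan}(ii), for $n$ large and every $k$ we have
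$$c\sum_{\g\in\bigcup_xR(x),\ |\g|=n}\mathbf 1_\Omega(k^{-1}k_\g)\,e^{-\J(a(\g))}\leq S_n(k,\eps).$$
Integrating over $k\in K$ shows that $Z_n'$ is at most a constant times $\sup_kS_n(k,\eps)$. Every element of $\G$ is within a fixed distance $n_0$ of a ray. So $Z_n$ is at most a constant times $\sum_{|l-n|\leq n_0}Z_l'$.

Proposition \ref{p.sums} now shows that $Z_n$ is bounded, and that there is $\delta>0$ such that
\begin{equation}\label{e.decay}
Z_n=O(e^{-\delta n})\quad\text{if $\bord\G$ is not homeomorphic to }\bS^m.
\end{equation}
If $\bord\G$ is homeomorphic to $\bS^m$, then $\inf_nZ_n>0$ by Proposition \ref{p.sums}(iii) and Lemma \ref{l.cartan}(i).

The form $\J$ is a non-empty sum of roots in $\Sigma_\theta$. By \eqref{e.anosov}, $\J(a(\g))$ lies between two increasing affine functions of $|\g|$. Hence boundedness of $Z_n$ gives $h_\G(\J)\leq1$, the estimate \eqref{e.decay} gives $h_\G(\J)<1$, and $\inf_nZ_n>0$ gives $h_\G(\J)\geq1$. \qed

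\section{Thickened limit sets}\label{s.thick}

\subsection{Neighborhoods in a slice}
Denote by $\fb_r$ the closed ball of radius $r$ in $\fn^-$.

\begin{prop}\label{p.nbhd}
Let $N_0$ be a singular subgroup of codimension $m$, and assume that $\bord\G$ is not homeomorphic to $\bS^m$. Then there is $\tau>0$ with the following property. Let $\mathcal G\subset G$ and $D\subset\Lambda$ be compact sets such that every flag of $D$ is transverse to every flag of $\mathcal Go^-$. Then, as $r\to0$ and uniformly in $g\in\mathcal G$,
$$\vol\big(\exp(\fb_r)\cdot\psi(g^{-1}D)\big)=O(r^\tau).$$
\end{prop}

\begin{proof}
Write $g=ks_0$ with $k\in K$ and $s_0$ in a compact subset of $B^-$. By equivariance of $\psi$ we may replace $g$ by $k$. There is $\eps>0$ such that all flags of $D$ are $\eps$-transverse to all these flags $ko^-$.

Fix $b>0$ with $\|\Ad\g^{-1}\|\leq e^{b|\g|}$ for all $\g\in\G$, and put $n=\lfloor b^{-1}\log(1/r)\rfloor$. If $|\g|=n$, then \eqref{e.frame} shows that $\Ad s(\g,k)^{-1}$ maps $\fb_r$ into $\fb_1$. By \eqref{e.cover},
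$$\exp(\fb_r)\cdot\psi(k^{-1}D)\subset\bigcup_{\g\in\G(k,\eps),\ |\g|=n}s(\g,k)\exp(\fb_1)\,C_\eps.$$
By Lemma \ref{l.cartan}(i) and \eqref{e.decay}, the right-hand side has volume $O(Z_n)=O(e^{-\delta n})$. So $\tau=\delta/b$ works, and it does not depend on $\mathcal G$ or $D$.
\end{proof}

\subsection{The slice of an orbit}
Let $\T\subset\F$ be a slim thickening. It is a finite union of $P$-orbits. Fix one of them, $O$, and put
$$\Th_O(\G)=\bigcup_{go\in\Lambda}gO.$$

By the Bruhat decomposition, $O$ contains a point fixed by a group $wBw^{-1}$ with $w\in W$. The group $L\cap wBw^{-1}$ is conjugate to $B^-_L$ under $W_\theta$. So $O$ contains a point $z$ fixed by $B_L^-$. Let $N_0$ be the stabilizer of $z$ in $N^-$. It is connected and normalized by $B^-_L$. If $n\in N_0$, then $z\in\Th(o)\cap\Th(no)$, so $o$ and $no$ are not transverse. Hence $N_0$ is singular.

The stabilizer $\fg_z$ of $z$ contains $\fa$, so it is the direct sum of $\fn_0$ and $\fp_z=\fp\cap\fg_z$. It follows that the codimension of $N_0$ in $N^-$ equals the codimension $m_O$ of $O$ in $\F$.

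\begin{prop}\label{p.small}
If $\bord\G$ is not homeomorphic to $\bS^{m_O}$, then $\Hff\Th_O(\G)<\dim\F$.
\end{prop}

\begin{proof}
Put $\tilde\Lambda=\{g\in G:go\in\Lambda\}$, so that $\Th_O(\G)=\tilde\Lambda z$. Let $\tau$ be given by Proposition \ref{p.nbhd}. As $\tilde\Lambda$ is second countable, it suffices to show that each $g_0\in\tilde\Lambda$ has a neighborhood $V$ in $\tilde\Lambda$ with $\Hff(Vz)\leq\dim\F-\tau$.

Choose a complement $\fu$ of $\fp_z$ in $\fp$, so that $\dim\fu=\dim O$. For $u\in\fu$ put $g_u=g_0\exp(u)$. Choose a closed ball $\mathcal U\subset\fu$ about $0$, and a compact neighborhood $D$ of $g_0o$ in $\Lambda$, such that the flags of $D$ are transverse to $g_uo^-$ for all $u\in2\,\mathcal U$. Consider
$$\mathcal Z=\big\{\big(u,\psi(g_u^{-1}f)\big):u\in\mathcal U,\ f\in D\big\}\subset\fu\times E.$$
The map $u\mapsto\psi(g_u^{-1}f)$ is Lipschitz on $2\,\mathcal U$, uniformly in $f\in D$. So there is a constant $c$ such that, for small $r$, the $r$-neighborhood of $\mathcal Z$ meets each $\{u\}\times E$ inside $\exp(\fb_{cr})\cdot\psi(g_u^{-1}D)$. By Proposition \ref{p.nbhd} and Fubini's theorem, this neighborhood has volume $O(r^\tau)$. Hence
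$$\Hff\mathcal Z\leq\dim\fu+m_O-\tau=\dim\F-\tau.$$

Since $\fg=\fu\oplus\fn^-\oplus\fp_z$, every $g$ near $g_0$ can be written $g=g_unp$, with $u\in\mathcal U$, $n\in N^-$, and $p\in P$ fixing $z$. Suppose that such a $g$ belongs to $\tilde\Lambda$ and that $go\in D$. Then $nN_0=\psi(g_u^{-1}go)$, so $(u,nN_0)\in\mathcal Z$. Moreover $gz=g_unz$. Thus, for a small neighborhood $V$ of $g_0$, the set $Vz$ lies in the image of $\mathcal Z$ under the smooth map $(u,nN_0)\mapsto g_unz$.
\end{proof}

\begin{prop}\label{p.full}
Assume that $\bord\G$ is homeomorphic to $\bS^{m_O}$, and let $X$ be the closure of $O$. Then the sets $gX$, for $go\in\Lambda$, are the fibers of a fiber bundle $\F\to\Lambda$.
\end{prop}

\begin{proof}
Let $\mathcal X\to\Lambda$ be the restriction of the bundle $G\times_PX\to\F_\theta$. By slimness, the natural map $\mathcal X\to\F$ is injective. As $\mathcal X$ is compact, it is an embedding. We must show that it is onto.

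The set $X$ is a Schubert variety, that is, the closure of one Bruhat cell, of dimension $d=\dim\F-m_O$. The Bruhat cells form a cell decomposition of $\F$ whose boundary maps vanish modulo $2$ (Duistermaat--Kolk--Varadarajan \cite{DKV}). So $H^d(X;\Z/2)=\Z/2$. The top corner of the Leray--Serre spectral sequence gives
$$H^{\dim\F}(\mathcal X;\Z/2)=H^{m_O}\big(\bS^{m_O};H^d(X;\Z/2)\big)=\Z/2.$$
The space $\mathcal X$ is compact and locally contractible, so this is also its \v Cech cohomology. By Alexander duality, a proper compact subset of the connected closed manifold $\F$ has no \v Cech cohomology in degree $\dim\F$. Hence $\mathcal X=\F$.
\end{proof}

\subsection{Proof of Theorem \ref{t.A}}
Suppose first that $\bord\G$ is homeomorphic to $\bS^{m_O}$ for some orbit $O\subset\T$. By Proposition \ref{p.full}, the translates $gX$ with $go\in\Lambda$ cover $\F$. The larger sets $g\T$ are pairwise disjoint, so $\T=X$. In particular $m_O=m$. Finally, fix $f\in\Lambda$. The complement of $\Th(f)$ is covered by the thickenings of the other limit points, which are transverse to $f$. So $\T$ is balanced.

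Since some orbit $O\subset\T$ has codimension $m$, this proves (ii). It also shows that, under the assumption of (i), $\bord\G$ is not a sphere of dimension $m_O$ for any orbit $O\subset\T$. Proposition \ref{p.small} then applies to each of the finitely many orbits, and (i) follows. \qed

\medskip
Corollary \ref{c.ahlfors} is immediate. We record the case of the limit set itself, which includes the exceptional flag manifolds left out of Theorem \ref{t.B}.

\begin{cor}\label{c.limit}
Let $\sigma\subset\Pi$ be non-empty and let $\G$ be $\sigma$-Anosov. Then $\Hff\Lambda_\sigma<\dim\F_\sigma$, unless $\sigma$ consists of the simple root of a factor of rank one and $\Lambda_\sigma=\F_\sigma$.
\end{cor}

\begin{proof}
Apply Theorem \ref{t.A} with $\theta=\sigma\cup\iota\sigma$, $\F=\F_\sigma$ and $\T$ the base point. In case (ii), all points of $\F_\sigma$ but one are transverse to a given flag of $\Lambda_{\iota\sigma}$. So $\F_\sigma$ has exactly two Bruhat cells, and $W_\sigma$ has index $2$ in $W$. This happens only when $\sigma$ consists of the simple root of a factor of rank one.
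\end{proof}

\section{The dimension gap}\label{s.gap}

In this section $\theta\subset\Pi$ is an arbitrary non-empty set, and $\G$ is $\theta$-Anosov. We put $\hat\theta=\theta\cup\iota\theta$. Singular subgroups are taken in $N^-_{\hat\theta}$. For $a\in\fa^+$, let
$$\lambda(a)=\max_{\beta\in\Sigma_\theta}\beta(a).$$

\subsection{Boxes}
The following covering argument is a variant of the one used for the affinity exponent in \cite[\S3]{PSW} and in \cite{LL}.

\begin{prop}\label{p.gap}
Let $\J_1,\dots,\J_l$ be transverse Jacobians of singular subgroups, and let $c>0$ satisfy
$$\max_i\,(2\rho_\theta-\J_i)\geq c\,\lambda\quad\text{on }\fa^+.$$
Then $\Mink\Lambda_\theta\leq\dim\F_\theta-c$.
\end{prop}

\begin{proof}
Let $r>0$ be small. On each geodesic ray from the identity, take the first element $\g$ with $\lambda(a(\g))\geq\log(1/r)$. Let $\G_r$ be the set of these elements. The function $\lambda\circ a$ changes by a bounded amount at each step, so $e^{-\lambda(a(\g))}$ is comparable to $r$ on $\G_r$. By \eqref{e.anosov}, the elements of $\G_r$ have length $O(\log(1/r))$. Their minimal length tends to infinity as $r\to0$.

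Let $\g\in\G_r\cap R(x)$. By Lemma \ref{l.rays}, $l_\g\g^{-1}\xi(x)$ lies in a fixed compact subset of $N^-_{\hat\theta}o$. Projecting to $\F_\theta$, we find a fixed ball $\fb\subset\fn_\theta^-$ such that $\Lambda_\theta$ is covered by the sets
$$k_\g\exp\big(\Ad(\exp a(\g))\,\fb\big)\,o,\qquad\g\in\G_r.$$
The set $\Ad(\exp a(\g))\,\fb$ lies in a box with $\dim\fg_\beta$ sides of length comparable to $e^{-\beta(a(\g))}$, for each $\beta\in\Sigma_\theta$. None of these lengths is smaller than a constant times $r$. The map $v\mapsto\exp(v)o$ is Lipschitz on $\fb$, and $k_\g$ is an isometry. So the set attached to $\g$ is covered by $O\big(e^{-2\rho_\theta(a(\g))}r^{-\dim\F_\theta}\big)$ balls of radius $r$.

By hypothesis, $e^{-2\rho_\theta(a(\g))}\leq r^c\sum_ie^{-\J_i(a(\g))}$ for $\g\in\G_r$. By Theorem \ref{t.C}, the sum of $e^{-\J_i(a(\g))}$ over $\G_r$ is $O(\log(1/r))$. Hence $\Lambda_\theta$ is covered by $O\big(r^{c-\dim\F_\theta}\log(1/r)\big)$ balls of radius $r$.
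\end{proof}

\begin{ex}\label{e.SL}
Let $G=\SL_d(\R)$ with $d\geq3$, and let $\F_\theta$ be the space of incident pairs of a line and a hyperplane. The fibers of the two projections of $\F_\theta$ give singular subgroups, with transverse Jacobians $d\,a_1$ and $-d\,a_d$. Here $\lambda=a_1-a_d$ and $2\rho_\theta=(d-1)\lambda$. Proposition \ref{p.gap} applies with $c=(d-2)/2$. The bound of \cite{LL} for this flag manifold is $c=1/2$.
\end{ex}

\subsection{Proof of Theorem \ref{t.B}}
We construct singular subgroups from root groups. Let $\beta\in\Sigma_\theta$ be a root such that $2\beta$ is not a root, and let $s_\beta$ be its reflection. Put
$$N_\beta=\exp(\fg_{-\beta})\cdot\big(N^-_{\hat\theta}\cap L_\theta\big).$$
The Bruhat decomposition in rank one gives $N_\beta\subset P_\theta\cup P_\theta s_\beta P_\theta$. On the other hand, if $no\in\F_{\hat\theta}$ is transverse to $o$, then $n\in P_\theta w_0P_\theta$. So we have the following criterion.

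\medskip
\noindent$(*)$ \emph{If $N_\beta$ is a subgroup normalized by $B^-\cap L_{\hat\theta}$, and $s_\beta\notin W_\theta w_0W_\theta$, then $N_\beta$ is singular. Its transverse Jacobian is $2\rho_\theta-(\dim\fg_\beta)\beta$.}

\medskip
Let $\beta_1,\dots,\beta_l$ be the highest roots of the simple factors that contain a root of $\theta$. Then $\lambda=\max_i\beta_i$. The group $\exp(\fg_{-\beta_i})$ is normal in $B^-$, so each $N_{\beta_i}$ is a subgroup normalized by $B^-\cap L_{\hat\theta}$.

\smallskip
\noindent\emph{Case 1: $s_{\beta_i}\notin W_\theta w_0W_\theta$ for every $i$.} By $(*)$, Proposition \ref{p.gap} applies with $c=1$. This case always holds when $l\geq2$, because $s_{\beta_i}$ is trivial in the other factors.

\smallskip
\noindent\emph{Case 2: $l=1$, and $\beta=\beta_1$ satisfies $s_\beta\in W_\theta w_0W_\theta$.} We first identify $\theta$. Take $\alpha\in\theta$, and let $\omega\in\fa$ be the vector on which $\alpha$ equals $1$ and the other simple roots vanish. It is fixed by $W_\theta$, so
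$$\langle s_\beta\omega,\omega\rangle=\langle w_0\omega,\omega\rangle=-\langle\iota\omega,\omega\rangle.$$
Equivalently, $\|\omega\|^2+\langle\iota\omega,\omega\rangle=2\beta(\omega)^2/\|\beta\|^2$. Since $\iota\beta=\beta$, this says that $\omega'=\omega+\iota\omega$ satisfies
$$\|\omega'\|^2\,\|\beta\|^2=\beta(\omega')^2.$$
By the equality case of the Cauchy--Schwarz inequality, $\omega'$ is proportional to the coroot $\beta^\vee$. So the simple roots that are not orthogonal to $\beta$ are exactly $\alpha$ and $\iota\alpha$. This holds for every $\alpha\in\theta$, so $\theta\subset\{\alpha,\iota\alpha\}$.

The highest root is non-orthogonal to two distinct simple roots only in type $A_n$, $n\geq2$, where these are the ends of the diagram. As $\theta$ is not exceptional, we conclude that
$$\theta=\hat\theta=\{\alpha,\iota\alpha\},$$
and that the factor has rank at least $2$. Together with Case 1, this proves the second assertion of the theorem.

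Since $\beta$ is the highest root, it is the only root that takes the value $2$ on $\beta^\vee$. The roots $\alpha$ and $\iota\alpha$ are not proportional to $\beta$, and they take the value $1$. So the coefficients of $\beta$ on the roots of $\theta$ add up to $2$. As $\iota\beta=\beta$, we get
\begin{equation}\label{e.half}
\beta\geq\alpha+\iota\alpha\quad\text{on }\fa^+.
\end{equation}

Consider the root $\beta'=\beta-\alpha=-s_\beta\alpha$, which lies in $\Sigma_\theta$. We check that $(*)$ applies to it.
\begin{itemize}
\item The form $2\beta'$ is not a root. Otherwise it would take the value $2$ on $\beta^\vee$ and equal $\beta$, and $\alpha$ would be proportional to $\beta$. So $N_{\beta'}=\exp(\fg_{-\beta'})$ is a subgroup.
\item Let $\delta$ be a positive root in the span of $\Pi-\theta$. Then $s_\beta\delta=\delta$, so $\beta'+\delta=-s_\beta(\alpha-\delta)$. This is not a root, because $\alpha-\delta$ has coefficients of both signs. So $B^-\cap L_\theta$ normalizes $N_{\beta'}$.
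\item The group $W_\theta$ fixes $\beta^\vee$, and $w_0\beta^\vee=-\beta^\vee$. So every element of $W_\theta w_0W_\theta$ sends $\beta^\vee$ to $-\beta^\vee$. The reflection $s_{\beta'}$ does not, since $\beta'$ is not proportional to $\beta$.
\end{itemize}
The same holds for $\beta-\iota\alpha$. We obtain transverse Jacobians $\J_1$ and $\J_2$ such that, on $\fa^+$,
$$\max_i\,(2\rho_\theta-\J_i)\geq\max\{\beta-\alpha,\ \beta-\iota\alpha\}\geq\tfrac12\beta=\tfrac12\lambda,$$
where the second inequality is \eqref{e.half}. Proposition \ref{p.gap} applies with $c=\frac12$. \qed

\end{document}
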